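\documentclass[11pt]{amsart}
\usepackage{fullpage,cite,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\dil}{dil}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}

\begin{document}
\title{Null-cobordisms with polylogarithmic overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  How much larger than a null-cobordant Riemannian manifold must a
  null-cobordism be, if both are to have bounded local geometry?  Gromov
  conjectured that a constant factor suffices.  For an $n$-manifold of volume
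  $V$, the best known bound has been $O(V^{1+\epsi})$.  We lower this to
  $O(V\log^nV)$, for oriented and unoriented manifolds and with the boundary
  metric prescribed.  In the unoriented case we save a further factor of
  $\log\log V$.

  The proof carries out Thom's construction in a product of hyperbolic planes,
  at a scale which varies from point to point.  The integral obstructions that
  arise in the oriented case are kept small by cancellation among randomly
  placed simplices.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Thom's theory \cite{Thom} decides whether a closed manifold bounds, but it
extracts the bounding manifold from a nullhomotopy which is only known to exist.
Gromov \cite{GroPC,GrQHT} asked how large the bounding manifold has to be.  To
make sense of this, one first rules out complexity at small scales.  Write
$\geo(M)\le\beta$ if the sectional curvatures of $M$ lie in $[-\beta^2,\beta^2]$
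and its injectivity radius is at least $1/\beta$.  If $M$ has boundary, we ask
that the metric be a product within distance $1$ of the boundary, and impose
these bounds on the double.  The \emph{complexity} of a compact smooth manifold
is the infimum of the volumes of its metrics with $\geo\le1$.  Gromov conjectured
that a null-cobordant $n$-manifold of complexity $V$ has a null-cobordism of
complexity $O(V)$.

Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} proved a polynomial bound.
In an appendix to the published version of that paper, Manin and Weinberger
improved it to $O(V^{1+\epsi})$ for every $\epsi>0$.  They later obtained the
same estimate for PL manifolds of bounded geometry \cite{MW}, which in dimension
three supersedes the quadratic bound of Costantino and Thurston \cite{CoTh}, and
they left open the possibility of a bound that is linear up to logarithms.
Linear bounds are known for a different problem, in which a map to $BG$ is
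simplified by a bordism after the group $G$ has been enlarged \cite{CL,Lim}.  For
Gromov's problem itself, the recent account in \cite{Lim} still records
$V^{1+\epsi}$.  We replace $V^\epsi$ by a power of the logarithm.

\begin{thmA}\label{main}
  For every $n\ge1$ there are constants $\beta(n)$ and $c(n)$ with the following
  property.  Let $(M,g)$ be a closed (oriented) null-cobordant Riemannian
  $n$-manifold with $\geo(M,g)\le1$ and volume $V$.  Then $(M,g)$ is the boundary
  of a compact (oriented) Riemannian manifold $W$ with $\geo(W)\le\beta(n)$ and
  $$\vol W\le c(n)\,V\log^n(2+V).$$
\end{thmA}

Rescaling $W$, we see that a null-cobordant manifold of complexity $V$ has a
null-cobordism of complexity $O(V\log^n(2+V))$.  The theorem says more than this,
since it recovers the metric on $M$ and not only its diffeomorphism type.
Without orientations we can do slightly better.

\begin{thmA}\label{unor}
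  In the unoriented case, and for $n\ge2$, the manifold $W$ in Theorem \ref{main}
  can be chosen so that
  $$\vol W\le c(n)\,\frac{V\log^n(2+V)}{\log\log(16+V)}.$$
\end{thmA}

Neither theorem settles Gromov's conjecture, and we prove no lower bound.

\subsection{Leaving Euclidean space}

The polynomial loss in \cite{CDMW} comes from embedding $M$ in a Euclidean ball.
If $M$ resembles an expander, then any ball in which it embeds with unit
thickness has volume larger than $V$ by a power of $V$; see \cite{GrGu}.  But
Thom's construction works in any Riemannian ball, and some are much more
economical.  Barrett and Hume \cite{BH} showed that a bounded-degree graph on $V$
vertices embeds thickly in a symmetric space of higher rank with volume
$O(V\log V)$.  The closest antecedent to this paper is Berdnikov's construction
of \emph{parsimonious cones} \cite{Berd}.  He uses a family of binary trees over
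a simplex to place an $n$-complex with $V$ simplices, up to homotopy equivalence,
in a bounded-degree triangulated ball with $O(V\log^nV)$ simplices.  The case of
graphs has been used for quantum codes in \cite{HLL,YCHLW}.  Our map in
Section \ref{S:iso} is a randomized relative of these constructions, and the
exponent $n$ arises in the same way as in \cite{Berd}.

In the unoriented case the relevant homotopy groups of the Thom space are finite.
One should then be able to derive a bound of order $V\log^nV$ from \cite{Berd}
and \cite{CDMW}, although we have not seen this done.  Theorem \ref{unor} goes
below the size of those cones.  In the oriented case a small ambient ball is not
enough.  One must also fill the fundamental cycle of $M$ and the cycles dual to
its Pontryagin classes, and the multiplicities of the fillings contribute to the
volume of $W$.

\subsection{Outline of the proofs}

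Let $k\approx\log_2V$.  We give each vertex of a triangulation of $M$ a random
binary word of length $k$.  These words determine a map from $M$, dilated by a
factor of $k$, to a region of volume about $2^kk^n$ in a product of $n+1$
hyperbolic planes.  The image lies near a horosphere bounding this region, and
each unit cell there is crossed by a bounded number of simplices on average.

The obvious filling of a cycle in $M$ is the cone over it.  At depth $j$ below
the horosphere there are about $2^{k-j}k^n$ cells, and each is crossed by about
$2^j$ simplices of the cone.  If we counted these separately, every depth would
contribute $2^kk^n$ and we would lose another logarithm.  However, after an
explicit correction for the mean, the signed multiplicity is only about
$2^{j/2}$.  In high codimension, a multiplicity $\mu$ can be accommodated by a
local change of scale which multiplies volume by at most $\mu^{3/2}$.  Since
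$\sum_j2^{-j}2^{3j/4}$ converges, nothing is lost.  A change of scale also makes
room for an embedding in the cells that are unusually crowded.

These estimates occupy Section \ref{S:iso}.  Section \ref{S:ext} turns bounded
differential forms into Lipschitz maps to the Thom space, following Guth
\cite{Guth} and Manin \cite{Plato}; the possibility of varying the scale in that
argument is mentioned in \cite{Plato}.  Theorem \ref{main} is proved in
Section \ref{S:cob}.  In Section \ref{S:pair} we cut the resulting null-cobordism
into pieces so small that almost every shape occurs many times, and cancel these
in pairs.  This proves Theorem \ref{unor}.

\section{Preliminaries}

We write $x\lesssim y$ if $x\le Cy$ for a constant $C$ depending only on $n$, and
we call a quantity \emph{bounded} if it is $\lesssim1$.  All dimensions will
depend only on $n$.  The closed $1$-neighborhood of a set $S$ is written
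$N_1(S)$.

\subsection{Tame manifolds}

A complete Riemannian manifold is \emph{tame} if its injectivity radius is
$\gtrsim1$ and each covariant derivative of its curvature is bounded, by a
constant which may depend on the order.  In normal coordinates on balls of radius
$\gtrsim1$, the metric and the transition maps then have bounded derivatives of
each order \cite{Schick}.  A smooth map is \emph{tame} if its derivatives of each
positive order are bounded in such coordinates.  A manifold with boundary is tame
if it has a product collar of width $1$ and its double is tame.

A \emph{$\delta$-net} is a maximal $\delta$-separated set; we always take
$\delta\gtrsim1$ and small compared with the injectivity radius.  In a tame
manifold, a ball of bounded radius contains boundedly many points of a net.  So a
net gives a tame partition of unity, and it can be colored with boundedly many
colors so that points of the same color are more than $10\delta$ apart.  We also
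use the fact that a tame manifold has a smooth triangulation which is
bilipschitz, with bounded constant, to a complex made of standard unit simplices
\cite{Attie,Bow}.  Its vertex degrees are bounded.

The first lemma allows us to assume that $M$ is tame.

\begin{lem}\label{ricci}
  Let $(M,g)$ be closed with $\geo(M,g)\le1$.  There is a tame metric $g'$ on
  $M$, bilipschitz to $g$ with bounded constant, and a metric on $M\times[0,3]$
  with $\geo\lesssim1$ and volume $\lesssim\vol(M,g)$ whose two ends are $(M,g)$
  and $(M,g')$.
\end{lem}
\begin{proof}
  The Ricci flow $g(\tau)$ starting at $g$ exists for a time $\tau_0\gtrsim1$ and
  satisfies $|\nabla^j\mathrm{Rm}|\lesssim\tau^{-j/2}$ for each $j$ \cite{Shi}.
  In particular the metrics $g(\tau)$ are uniformly bilipschitz.  Put
  $g'=g(\tau_0)$ and $g_s=g(\tau(s))$, where $\tau(s)=\tau_0\chi(s)^2$ and
  $\chi:[0,3]\to[0,1]$ is a fixed smooth function equal to $0$ on $[0,1]$ and $1$
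  on $[2,3]$.  Then $|\tau'|\lesssim\tau^{1/2}$, while
  $|\nabla\mathrm{Ric}|\lesssim\tau^{-1/2}$ and
  $|\partial_\tau\mathrm{Ric}|\lesssim\tau^{-1}$.  So $\partial_sg_s$,
  $\nabla\partial_sg_s$ and $\partial_s^2g_s$ are bounded, and hence so is the
  curvature of $g_s+ds^2$.  Unit balls for $g'$ and for $g_s+ds^2$ have volume
  $\gtrsim1$, so their injectivity radii are $\gtrsim1$ by \cite{CGT}.
\end{proof}

\subsection{Changes of scale}

A \emph{scale function} on a tame manifold $(X,\gamma)$ is a tame function
$\rho:X\to(0,1]$.  We do not assume any lower bound on $\rho$.

\begin{lem}\label{scale}
  \leavevmode
  \begin{enumerate}[label=(\alph*)]
  \item If $\rho$ is a scale function, then $\rho^{-2}\gamma$ is tame.  A tame
    map $e:(X',\gamma')\to(X,\gamma)$ remains tame for the metrics
    $(\rho\circ e)^{-2}\gamma'$ and $\rho^{-2}\gamma$.
  \item For any locally bounded $\lambda:X\to[1,\infty)$ there is a scale
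    function with
    $$\lambda(x)\le1/\rho(x)\le\sup_{B(x,2)}\lambda.$$
  \end{enumerate}
\end{lem}
\begin{proof}
  Since $\rho$ is Lipschitz, $\rho/\rho(x)$ lies in $[1/2,2]$ on a ball of radius
  $\gtrsim\rho(x)$ about $x$.  Dilate normal coordinates on this ball by
  $1/\rho(x)$.  In the new coordinates the $j$th derivatives of $\rho/\rho(x)$
  are $\lesssim\rho(x)^{j-1}\le1$, and the same holds for $e$ when both charts
  are dilated.  This gives (a).  For (b), take a tame partition of unity $\psi_p$
  subordinate to the balls $B(p,1)$ about the points of a net, and put
  $\rho=\sum_p\psi_p/\sup_{B(p,1)}\lambda$.
\end{proof}

\subsection{Uniform transversality}

Let $O$ be an open subset of a tame manifold $X$.  Let $P$ be a tame map from $O$
to the orthogonal projections of rank $r$ in some $\R^d$, and let $v=Pv$ be a
bounded tame section of the resulting bundle.  We call $v$ \emph{uniformly
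transverse} on a set if $|v|+\sigma_r(P\,dv)\gtrsim1$ there, where $\sigma_r$ is
the $r$th largest singular value.  The following is a soft version of Donaldson's
globalization argument \cite{Don}.

\begin{lem}\label{trans}
  Suppose that $\{|v|\le1/2\}$ is at distance $\gtrsim1$ from $X\setminus O$, and
  that $v$ is uniformly transverse on $O\cap N_1(A)$ for some $A\subset X$.  Then
  there is a tame section $v'$, uniformly transverse on $O$, with
  $|v'-v|\le1/4$ and with $v'=v$ on $O\cap A$.  Its zero set $Y$ is a tame
  submanifold with a tame tubular neighborhood of radius $\gtrsim1$, and
  $\vol(Y\cap S)\lesssim\vol N_1(S)$ for every measurable $S$.
\end{lem}
\begin{proof}
  Cover $\{|v|\le1/2\}\setminus N_1(A)$ by balls $B(p,\delta)$ about points of a
  colored net, with $\delta$ so small that $B(p,3\delta)\subset O\setminus A$.
  Let $\chi_p$ be a tame bump function equal to $1$ on $B(p,\delta)$ and
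  supported in $B(p,2\delta)$.  By Sard's theorem, for each $\epsi>0$ there is
  a $y\in\R^d$ with $|y|\le\epsi$ such that $v+\chi_pPy$ is transverse to zero on
  the closed ball of radius $\delta$.  Transversality on a compact set is an open
  condition, and in normal coordinates the pairs $(P,v)$ range over a precompact
  subset of $C^\infty$.  So $y$ can be chosen to make $|v|+\sigma_r(P\,dv)$ at
  least some $\eta(n,\epsi)>0$ on this ball.

  Make these perturbations for one color at a time.  Choose each $\epsi$ small
  compared with the values of $\eta$ already achieved and with the transversality
  on $N_1(A)$.  After boundedly many steps we obtain $v'$.  By the implicit
  function theorem, in a ball of radius $\gtrsim1$ about any of its points $Y$ is
  a single graph with bounded derivatives.  The remaining claims follow.
\end{proof}

\section{Isoperimetry in a product of hyperbolic planes}\label{S:iso}

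Fix a closed tame $n$-manifold $(M,g)$ of volume $V$, and put
$$k=\lceil\log_2(2+V)\rceil,\qquad M_k=(M,k^2g),\qquad\VV=2^kk^n.$$
Since $V\gtrsim1$, the number $2^k$ is comparable to $V$, and $\VV$ is comparable
to both $\vol M_k$ and $V\log^n(2+V)$.

\subsection{The ambient space}

Let $\HH$ be the plane with metric $4^adx^2+da^2$.  This is a hyperbolic plane,
and the metric is left invariant for the group law
$(x,a)(x',a')=(x+2^{-a}x',a+a')$.  Let
$$Z=\HH^{n+1}\times\R^D,$$
with product metric $\gamma$ and coordinates $(x_0,a_0,\dots,x_n,a_n,w)$.  The
integer $D=D(n)$ will be fixed in Section \ref{S:cob}.  Write $N=\dim Z$.  Left
translations of $Z$ are affine in these coordinates.  For bounded $C\ge1$, let
$$\Omega_C=\Bigl\{|x_i|<C,\ a_i>-C,\ \sum a_i<k+C,\ |w|<C\Bigr\}.$$
This set is convex in coordinates, and any neighborhood of it of bounded radius
lies in some $\Omega_{C'}$.  The volume density is $2^{\sum a_i}$, so
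$$\vol\Omega_C\lesssim\VV.$$

We use real currents of finite mass \cite{Fed}, and regard a compactly supported
$j$-form on $Z$ as a current of dimension $N-j$.  For a current or measure $S$,
let $|S|(B)$ be its mass in $B$, and put
$$\lVert S\rVert_p^p=\int_Z|S|(B(y,1))^p\,dy.$$
Since $Z$ is homogeneous, replacing $1$ by another bounded radius changes this
norm by a bounded factor.  If $S=\sum S_Q$, where the supports of the $S_Q$ have
bounded diameter and each unit ball meets boundedly many of them, then
\begin{equation}\label{pieces}
  \lVert S\rVert_p^p\lesssim_p\sum_Q(\mass S_Q)^p.
\end{equation}

\subsection{A random map}

When $M$ is oriented, a closed form $\theta$ on $M$ defines a cycle
$z_\theta:\ph\mapsto\int_M\theta\wedge\ph$ of dimension $n-\deg\theta$.

\begin{prop}\label{random}
  Let $\Theta$ be a set of boundedly many closed forms on $M$, empty unless $M$
  is oriented.  Suppose that each $\theta\in\Theta$ has $|\theta|_g\lesssim1$ and
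  $\deg\theta\ne1$, and that $\int_M\theta=0$ if $\deg\theta=n$.  Then there is a
  map $\Phi:M_k\to\Omega_2\cap\{w=0\}$ with bounded Lipschitz constant such that:
  \begin{enumerate}[label=(\alph*)]
  \item the measure $m=\Phi_*\vol_{M_k}$ satisfies
    $\lVert m\rVert_p^p\lesssim_p\VV$ for every $p\ge1$;
  \item for each $\theta\in\Theta$ there is a current $S_\theta$ supported in
    $\Omega_2$ with $\partial S_\theta=\Phi_*z_\theta$ and
    $\lVert S_\theta\rVert_{3/2}^{3/2}\lesssim\VV$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Triangulate $(M,g)$ as above and subdivide barycentrically.  The vertices are
  then colored by $0,\dots,n$, and every $n$-simplex has one vertex of each
  color.  The letter $\sigma$ will range over the $n$-simplices.  There are
  $\lesssim2^k$ of these, and each meets boundedly many others.  Let
  $$\Delta=\Bigl\{a\in\R_{\ge0}^{n+1}:\sum a_i\le k\Bigr\},\qquad
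  \Delta_0=\Bigl\{a\in\Delta:\sum a_i=k\Bigr\}.$$
  Barycentric coordinates, multiplied by $k$, give a map $\tau:M_k\to\Delta_0$
  which is bilipschitz on each $\sigma$ with bounded constant.

  For a binary word $b=b_1\cdots b_k$, let $\Gamma_b:[0,k]\to\HH$ be the path
  which is affine between consecutive integers and satisfies
  $$\Gamma_b(j)=\Bigl(\sum_{l\le j}b_l2^{-l},\ j\Bigr),\qquad j=0,\dots,k.$$
  Its speed is at most $\sqrt2$, and its restriction to $[0,j]$ depends only on
  the first $j$ letters.  Give the vertices of the triangulation independent,
  uniformly random words.  If the vertices of $\sigma$ have words
  $b^0,\dots,b^n$, in order of color, define
  $$\Psi_\sigma:\Delta\to Z,\qquad
  \Psi_\sigma(a)=(\Gamma_{b^0}(a_0),\dots,\Gamma_{b^n}(a_n),0).$$
  When $a_i=0$, this does not depend on $b^i$.  Hence the formula
  $H(s,q)=\Psi_\sigma(s\tau(q))$ for $q\in\sigma$ defines a Lipschitz homotopy
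  $H:[0,1]\times M\to Z$ starting at a constant map.  We put $\Phi=H(1,\cdot)$.
  Its Lipschitz constant on $M_k$ is bounded.

  By a \emph{box} we mean a tuple $Q=(Q_0,\dots,Q_n)$ of binary words with
  lengths $1\le l_i\le k$.  Put $|Q|=\sum l_i$ and $I_Q=\prod[l_i-1,l_i]$.  Let
  $X_{\sigma,Q}$ be $1$ if the word at the $i$th vertex of $\sigma$ begins with
  $Q_i$ for every $i$, and $0$ otherwise.  When $X_{\sigma,Q}=1$, the map
  $\Psi_\sigma$ agrees on $I_Q\cap\Delta$ with an affine map $j_Q:I_Q\to Z$ that
  depends only on $Q$.  We need the following observations.
  \begin{itemize}
  \item $\E X_{\sigma,Q}=2^{-|Q|}$, and the variables belonging to pairwise
    disjoint simplices are independent.
  \item There are at most $k^n2^l$ boxes with $|Q|=l$.
  \item $I_Q$ meets $\Delta$ only if $|Q|\le k+n+1$, and it meets $\Delta_0$ only
    if in addition $|Q|\ge k$.
  \item A unit ball in $Z$ meets boundedly many of the sets $j_Q(I_Q)$, since
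    distinct words of length $l$ give values of $x$ at least $2^{-l}$ apart.
  \end{itemize}

  Let $\mu_Q=\sum_\sigma X_{\sigma,Q}$.  The measure $m$ is a sum of measures of
  mass $\lesssim\mu_Q$ on the sets $j_Q(I_Q)$, over the $\lesssim\VV$ boxes with
  $k\le|Q|\le k+n+1$.  Divide the simplices into boundedly many families of
  pairwise disjoint ones.  For the boxes in question, this writes $\mu_Q$ as a
  sum of boundedly many binomial variables with bounded means.  By H\"older's
  inequality $\E e^{\mu_Q}\lesssim1$, so
  \begin{equation}\label{crowd}
    \E\sum_{k\le|Q|\le k+n+1}e^{\mu_Q}\lesssim\VV.
  \end{equation}
  By \eqref{pieces}, a bound $\lesssim\VV$ on this sum implies (a).

  Now fix $\theta\in\Theta$, and let $z=z_\theta$ have dimension $i$.  The
  current $S_1=H_*([0,1]\times z)$ has boundary $\Phi_*z$; when $i=0$ this uses
  $\int_M\theta=0$.  We estimate the fluctuation of $S_1$ and then replace its
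  mean by something smaller.

  \emph{The fluctuation.}  On $M_k$ we have $|\theta|\lesssim k^{i-n}$.  So the
  current $z_\sigma=\tau_*(z|_\sigma)$ has density $\lesssim k^{i-n}$ with
  respect to Lebesgue measure on $\Delta_0$.  Let $c_\sigma$ be the cone over
  $z_\sigma$ with apex $0$, so that $S_1=\sum_\sigma(\Psi_\sigma)_*c_\sigma$.
  The map $(s,y)\mapsto sy$ from $[0,1]\times\Delta_0$ to $\Delta$ has Jacobian
  comparable to $ks^n$, and it multiplies the mass of $[0,1]\times z_\sigma$ by
  $\lesssim ks^i$.  Therefore $c_\sigma$ is given by a field of $(i+1)$-vectors
  $\zeta_\sigma$ on $\Delta$ with
  $$|\zeta_\sigma(a)|\lesssim|a|^{i-n}.$$
  This bound has bounded integral over every unit cube in $\R^{n+1}$.  Now
  $S_1-\E S_1$ is the sum over $Q$ of the pushforwards by $j_Q$ of the currents
  with densities
  $$\sum_\sigma\bigl(X_{\sigma,Q}-2^{-|Q|}\bigr)\zeta_\sigma(a),
  \qquad a\in I_Q\cap\Delta.$$
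  Each term is independent of all but boundedly many others, so this sum has
  second moment $\lesssim2^{k-|Q|}|a|^{2(i-n)}$.  By Minkowski's integral
  inequality, the mass of the $Q$th current has second moment
  $\lesssim2^{k-|Q|}$.  Using \eqref{pieces} and Jensen's inequality, we get
  \begin{equation}\label{fluct}
    \E\lVert S_1-\E S_1\rVert_{3/2}^{3/2}\lesssim
    \sum_{l\le k+n+1}k^n2^l\cdot2^{3(k-l)/4}\lesssim\VV.
  \end{equation}

  \emph{The mean.}  The operator $\bar\Psi=\E(\Psi_\sigma)_*$ on currents in
  $\Delta$ does not depend on $\sigma$, and it commutes with $\partial$.  Thus
  $\E\Phi_*z=\bar\Psi\bar z$, where $\bar z=\sum_\sigma z_\sigma=\tau_*z$ is a
  cycle in $\Delta_0$ with density $\lesssim2^kk^{i-n}$.  If $i=n$, then
  $\bar z$ is a compactly supported $n$-cycle in an $n$-plane, so it vanishes and
  we put $\bar c=0$.  Otherwise $i\le n-2$, and we let $\bar c$ be the cone over
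  $\bar z$ from a vertex of $\Delta_0$.  Then $\partial\bar c=\bar z$, and the
  mass of $\bar c$ in any unit ball is
  $$\lesssim\int_0^1ks^i\cdot2^kk^{i-n}\cdot\min(s^{-n},k^n)\,ds\lesssim2^k.$$
  Since $\bar c$ lies in $\Delta_0$ and has absolutely continuous mass,
  $$\bar\Psi\bar c=\sum_{k\le|Q|\le k+n+1}2^{-|Q|}(j_Q)_*(\bar c|_{I_Q}).$$
  Every term has bounded mass, so
  $\lVert\bar\Psi\bar c\rVert_{3/2}^{3/2}\lesssim\VV$.

  The current $S_\theta=S_1-\E S_1+\bar\Psi\bar c$ has boundary $\Phi_*z$.  By
  Markov's inequality, there is a choice of words for which the random quantities
  in \eqref{crowd} and, for every $\theta$, in \eqref{fluct} are all
  $\lesssim\VV$.
\end{proof}

\subsection{From currents to forms}

\begin{lem}\label{smooth}
  Let $\ph$ be a smooth form on $Z$, and suppose that $\ph=\partial S$ for a
  current $S$ supported in $\Omega_C$.  Then $\ph=d\alpha$ for a smooth form
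  $\alpha$ supported in some $\Omega_{C'}$, with
  $$|\alpha(y)|\lesssim|S|(B(y,1))+\sup_{B(y,1)}|\ph|.$$
\end{lem}
\begin{proof}
  For $h$ in a small fixed neighborhood of the identity, the right translation
  $R_h$ moves every point by less than $1$ and has bounded derivative.  Let
  $\mathcal R=\int\chi(h)(R_h)_*\,dh$, where $\chi$ is a fixed smooth probability
  density on this neighborhood.  Then $\mathcal RS$ is a smooth form, and
  $|\mathcal RS(y)|\lesssim|S|(B(y,1))$ because everything commutes with left
  translations.  Moreover $\mathcal R\ph=\pm d\mathcal RS$.  Averaging the
  homotopy formula for the homotopies $s\mapsto R_{sh}$, where $sh$ is formed in
  coordinates, gives $\ph-\mathcal R\ph=d\alpha'$ with
  $|\alpha'(y)|\lesssim\sup_{B(y,1)}|\ph|$.  Take
  $\alpha=\alpha'\pm\mathcal RS$.
\end{proof}

\section{Building bounded extensions}\label{S:ext}

Put $r=N-n$, so that $r\ge n+2$.  Let $G$ be the Grassmannian of (oriented)
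$r$-planes in $\R^{2N}$, and let $\xi$ be its tautological bundle.  Our model for
the Thom space $T$ is the disk bundle of $\xi$ of radius $2$, with its boundary
collapsed to a point $*$.  We give $T$ a metric which is smooth away from $*$ and
conical near $*$.  Then $T$ is bilipschitz to a finite simplicial complex, and so
it is a Lipschitz neighborhood retract in a Euclidean space.  In particular, maps
and homotopies into $T$ can be taken to be Lipschitz on each cell.

In the oriented case, fix a Thom form $u$ supported in the open unit disk bundle.
For each monomial of degree at most $n$ in the Pontryagin classes of $\xi$,
including $1$, fix a closed form $\theta$ on $G$ representing it.  We refer to
the forms $\omega=u\wedge\theta$ on $T$ as the \emph{characteristic forms}.  In
the unoriented case there are none.  Let $\omega^j$ be the vector of the $d_j$
characteristic forms of degree $j$.

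By Thom's theorems \cite{Thom} (see also \cite[\S18]{MS}), $T$ is
$(r-1)$-connected, and for $j\le n$ the group $\pi_{r+j}(T)$ is the (oriented)
cobordism group in dimension $j$.  This group is finite in the unoriented case.
In the oriented case it is finitely generated, and the Pontryagin numbers form a
basis of its real dual.  Thus for every $j\le N$,
\begin{equation}\label{lattice}
  \text{integration of $\omega^j$ maps $\pi_j(T)$ onto a full lattice in
  $\R^{d_j}$, with finite kernel.}
\end{equation}

The next proposition is a simple form of Manin's shadowing principle
\cite{Plato}, which grew out of Guth's proof \cite{Guth} of the homotopy theorem
of \cite{CDMW}.  We include the argument.  For a map $F$ from a simplicial
complex to $T$, let $c_j(F)$ be the cochain
$\sigma\mapsto\int_\sigma F^*\omega^j$.

\begin{prop}\label{shadow}
  Let $X$ be a locally finite $(N+1)$-complex with the standard metric, and let
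  $A$ be a subcomplex.  Let $F:X\to T$ be Lipschitz on each simplex, with bounded
  constant on the simplices of $A$.  Suppose that for each $j\le N$ there is a
  $b_j\in C^{j-1}(X,A;\R^{d_j})$ with
  $\lVert c_j(F)+\delta b_j\rVert_\infty\lesssim1$.  Then $F|_A$ extends to a map
  $X\to T$ with bounded Lipschitz constant.
\end{prop}
\begin{proof}
  We first claim that for every $L$ there is an $L'$ with the following property.
  Let $\ph:\Delta^j\to T$ be a Lipschitz map of the standard simplex which is
  $L$-Lipschitz on the boundary.  If $j\le N$ and $|\int\ph^*\omega^j|\le L$,
  then $\ph$ is homotopic rel boundary to an $L'$-Lipschitz map.  If $j=N+1$,
  then $\ph|_{\partial\Delta^j}$ has an $L'$-Lipschitz extension.

  Indeed, by the Arzel\`a--Ascoli theorem there is a finite set of Lipschitz maps
  $\partial\Delta^j\to T$ such that every $L$-Lipschitz map is joined to one of
  them by an $O(L+1)$-Lipschitz homotopy.  Inserting this homotopy in a collar
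  changes the integral by an amount controlled by $L$.  So we may assume that the
  boundary map belongs to the finite set.  The classes rel boundary of its
  extensions form a torsor over $\pi_j(T)$.  For $j\le N$, by \eqref{lattice},
  only finitely many of them have integral below a given bound, and we fix a
  Lipschitz map in each.  For $j=N+1$ we fix a single extension.  This proves the
  claim.

  Next, by Stokes' theorem a homotopy $H$ of $F$ rel $A$ changes $c_j(F)$ by
  $\delta b'$, where $b'(\tau)=\pm\int_{\tau\times[0,1]}H^*\omega^j$.  Since $b'$
  vanishes on $A$, such a homotopy preserves the hypothesis.

  Suppose by induction that $F$ has bounded Lipschitz constant on the simplices
  of $A\cup X^{(j-1)}$, where $1\le j\le N$.  If $d_j>0$, we first make $c_j(F)$
  bounded.  For each $(j-1)$-simplex $\tau$ not in $A$, modify the stationary
  homotopy on $\tau\times[0,1]$, away from its boundary, by an element of
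  $\pi_j(T)$.  By \eqref{lattice}, this element can be chosen so that
  $|b'(\tau)-b_j(\tau)|\lesssim1$.  Extend to a homotopy of $F$ rel $A$.  The new
  map agrees with $F$ on $A\cup X^{(j-1)}$, and its $j$th cochain is
  $$c_j(F)+\delta b_j+\delta(b'-b_j),$$
  which is bounded.  Now use the claim to homotope the map on each $j$-simplex
  outside $A$, rel boundary, to one with bounded Lipschitz constant, and extend
  this homotopy over $X$ rel $A$.  This completes the inductive step.  Finally,
  the case $j=N+1$ of the claim fills in the top simplices.
\end{proof}

\section{Cobordisms of small volume}\label{S:cob}

We now prove Theorem \ref{main}.  By Lemma \ref{ricci}, it is enough to show that
a tame null-cobordant $(M,g)$ bounds a tame manifold of volume $\lesssim\VV$.  We
perturb $\Phi$ to an embedding, find small primitives for the pullbacks of the
characteristic forms under its Thom map, and use these to choose the scale at
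which to build a nullhomotopy.

\subsection{Embedding $M$ into $Z$}

We begin with a quantitative form of the usual embedding by charts.  Let $M'$ be
either $(M,g)$ or $M_k$.  Take a $\delta$-net in $M'$, with color classes
$P_1,\dots,P_J$, where $J$ depends only on $n$.  Suppose that each net point $p$
has been given a positive integer $h(p)$.  Let $\chi_p$ be a tame bump function
equal to $1$ on $B(p,2\delta)$ and supported in $B(p,3\delta)$.  Identifying each
$T_pM'$ isometrically with $\R^n$, define $E=(E_1,\dots,E_J)$ by
$$E_j=\sum_{p\in P_j}\chi_p\cdot\bigl(1,\ 1/h(p),\ \exp_p^{-1}\bigr):
M'\to\R^{n+2}.$$
This map is tame and has bounded image, and $|dE(v)|\gtrsim|v|$.  Suppose that
$q\in B(p,\delta)$ with $p\in P_j$, and let $q'$ be any point.  Either the first
coordinate of $E_j(q')$ is at most $1/2$, in which case $|E(q)-E(q')|\ge1/2$, or
$q'\in B(p',3\delta)$ for some $p'\in P_j$.  In the second case, dividing by the
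first coordinate shows that
\begin{equation}\label{sep}
  |E(q)-E(q')|\gtrsim\Bigl|\frac1{h(p)}-\frac1{h(p')}\Bigr|
  +|\exp_p^{-1}q-\exp_{p'}^{-1}q'|.
\end{equation}

Put $D_0=J(n+2)$ and $D=2D_0$.  Then $N\ge3n+2$, and therefore
\begin{equation}\label{codim}
  (N+1)/r\le3/2.
\end{equation}
The construction with $M'=(M,g)$ and $h\equiv1$ gives a tame immersion
$\iota:(M,g)\to\R^{D_0}$.  Regard $\R^{D_0}$ as the last $D_0$ coordinates of
$\R^N\subset\R^{2N}$, and let
$$\kappa:(M,g)\to G$$
send $q$ to the (oriented) normal space of $d\iota(T_qM)$ in $\R^N$.  This map is
tame.  In the oriented case, let $\Theta$ consist of the forms $\kappa^*\theta$,
where $u\wedge\theta$ is a characteristic form.  These are bounded in the metric
$g$, and their degrees are multiples of $4$.  Those of degree $n$ integrate to
normal Pontryagin numbers of $M$, which vanish.  In the unoriented case let
$\Theta$ be empty.  Fix $\Phi$, $m$ and the fillings given by
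Proposition \ref{random} for this $\Theta$.

Call a function on $Z$ \emph{moderate} if it is $\lesssim(1+m(B(y,R)))^R$ for
some bounded $R$.  Sums and products of moderate functions are moderate, and so
are their suprema over balls of bounded radius.  By Proposition \ref{random}(a),
\begin{equation}\label{moderate}
  \int_{\Omega_C}\mu\lesssim\VV\quad\text{and}\quad\int_Z\mu\,dm\lesssim\VV
  \qquad\text{for every moderate }\mu\ge0.
\end{equation}

\begin{lem}\label{embed}
  There are a tame embedding $e:M_k\to Z$ and a scale function $\rho_1$ on $Z$
  such that:
  \begin{enumerate}[label=(\alph*)]
  \item $|de(v)|\gtrsim|v|$, and the last $D_0$ coordinates of $e$ vanish;
  \item $e$ is joined to $\Phi$ by a homotopy $[0,1]\times M_k\to Z$ with bounded
    Lipschitz constant;
  \item $1/\rho_1$ is moderate;
  \item in the metric $\gamma_1=\rho_1^{-2}\gamma$, the submanifold $e(M)$ has a
    tame tubular neighborhood of radius $\gtrsim1$.
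  \end{enumerate}
\end{lem}
\begin{proof}
  Let $\psi_p$ be a tame partition of unity for the net in $M_k$, and put
  $\Phi'=\sum\psi_p\Phi(p)$, computed in the coordinates of $Z$.  Left
  translations commute with convex combinations.  Translating $\Phi(q)$ to the
  identity therefore shows that $\Phi'$ is tame near $q$ and that $\Phi'(q)$ is
  at bounded distance from $\Phi(q)$.

  Let $R_0$ be a large constant.  Choose the integers $h(p)$ greedily, so that
  $h(p)\ne h(p')$ whenever $p\ne p'$ and $d(\Phi p,\Phi p')\le R_0$.  Then $h(p)$
  is at most the number of net points mapped into $B(\Phi p,R_0)$.  The balls of
  radius $\delta/2$ about these points are disjoint, so
  $h(p)\lesssim m(B(\Phi p,R_1))$ for a bounded $R_1$.  Let $E$ be the resulting
  map $M_k\to\R^{D_0}$, and put
  $$e=(\Phi',E,0):M_k\to\HH^{n+1}\times\R^{D_0}\times\R^{D_0}.$$
  This map is tame and satisfies (a), and the straight-line homotopy gives (b).
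  Take $\rho_1$ from Lemma \ref{scale}(b) with $\lambda(y)=(1+m(B(y,R_2)))^2$,
  where $R_2$ is another large constant.  Then (c) holds.

  We claim that
  \begin{equation}\label{apart}
    d_\gamma(e(q),e(q'))\gtrsim\min\bigl(d_{M_k}(q,q'),\ \rho_1(e(q))\bigr).
  \end{equation}
  We may assume that the left side is less than $1/2$, so that \eqref{sep}
  applies and $d(\Phi p,\Phi p')\le R_0$.  If $p=p'$, the last term in
  \eqref{sep} is $\gtrsim d_{M_k}(q,q')$.  If $p\ne p'$, the first term is at
  least $1/(h(p)(h(p)+1))\gtrsim\rho_1(e(q))$.  This proves the claim.

  Give $M$ the metric $g_1=(\rho_1\circ e)^{-2}k^2g$.  By Lemma \ref{scale}(a),
  $e$ is a tame map $(M,g_1)\to(Z,\gamma_1)$.  If
  $d_{\gamma_1}(e(q),e(q'))=t$ is less than a small constant, then
  $d_\gamma(e(q),e(q'))\lesssim t\rho_1(e(q))$, and \eqref{apart} gives
  $d_{g_1}(q,q')\lesssim t$.  So $e$ is an embedding, and a ball of radius
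  $\gtrsim1$ in $(Z,\gamma_1)$ sees only one sheet of it.  Now (d) follows from
  the inverse function theorem.
\end{proof}

\subsection{The Thom map}

The left-invariant frame identifies each tangent space of $Z$ with $\R^N$.  By
Lemma \ref{embed}(a), the planes $de(T_qM)$ and $d\iota(T_qM)$ are then
orthogonal.  Let $U_q$ be the isometry from the first to the second given by the
polar decomposition of $k\,d\iota\circ de^{-1}$.  Consider the rotation of $\R^N$
which sends $v\mapsto U_qv$ and $U_qv\mapsto-v$ for $v\in de(T_qM)$, and fixes
the vectors orthogonal to both planes.  It depends tamely on $q\in M_k$, and it
carries the (oriented) normal space of $e$ to $\kappa(q)$.  So it identifies the
normal bundle of $e$ with $\kappa^*\xi$.

Using this identification and the tubular neighborhood of Lemma \ref{embed}(d),
scaled to have radius $2$, we obtain a Thom map
$$f:Z\to T,$$
equal to $*$ outside the tube.  For the metric $\gamma_1$, this map has bounded
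Lipschitz constant.  On the preimage of the disk bundle of radius $3/2$ it is
tame, and its fiber coordinate is uniformly transverse.

\begin{lem}\label{primitive}
  For each characteristic form $\omega$ there is a smooth form $\alpha_\omega$,
  supported in some $\Omega_C$, with $d\alpha_\omega=f^*\omega$ and
  $$\int_{\Omega_{C'}}\Bigl(\sup_{B(y,2)}|\alpha_\omega|_\gamma\Bigr)^{3/2}dy
  \lesssim\VV\qquad\text{for every bounded }C'.$$
\end{lem}
\begin{proof}
  Write $\omega=u\wedge\theta$ and $z=z_{\kappa^*\theta}$.  By integration along
  the fibers, the projection of the tube onto $e(M)$ carries the cycle
  $f^*\omega$ to $\pm e_*z$.  So the two differ by the boundary of the current
  swept out by the radial retraction.  Both $f^*\omega$ and the retraction are
  bounded in the metric $\gamma_1$, and $1/\rho_1$ is moderate.  Hence
  $|f^*\omega|_\gamma$ is moderate, and so is the mass of this current in
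  $B(y,1)$.

  Similarly, $e_*z-\Phi_*z$ is the boundary of the current swept out by the
  homotopy of Lemma \ref{embed}(b).  Since $z$ has bounded density on $M_k$, the
  mass of this current in $B(y,1)$ is moderate as well.  Finally, $\Phi_*z$
  bounds the current $S$ from Proposition \ref{random}(b).  Applying
  Lemma \ref{smooth} to the signed sum of these three currents gives a primitive
  with
  $$\sup_{B(y,2)}|\alpha_\omega|_\gamma\lesssim\mu(y)+|S|(B(y,3)),$$
  where $\mu$ is moderate.  The estimate follows from \eqref{moderate} and the
  bound on $\lVert S\rVert_{3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref*{main}}

Choose $\Omega=\Omega_C$ to contain the closed tube and the supports of all the
$\alpha_\omega$.  The one-point compactification of $\Omega$ is an $N$-sphere, on
which $f$ represents the cobordism class of $M$.  This class is zero.  So there
is a map $F:Z\times\R\to T$ with $F(y,t)=f(y)$ for $t\le1$, which equals $*$ when
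$t\ge2$ and when $y$ lies outside a compact subset of $\Omega$.  We may take $F$
to be Lipschitz, and smooth over the unit disk bundle, but we have no estimates
for it.

Let $\chi(t)$ be a fixed smooth function equal to $1$ for $t\le1$ and $0$ for
$t\ge2$.  For each characteristic form, put
$$\ph_\omega=d(\chi\alpha_\omega)=\chi f^*\omega+\chi'\,dt\wedge\alpha_\omega.$$
Then $\ph_\omega-F^*\omega$ is closed, has degree at most $N$, and is compactly
supported in $\Omega\times(0,3)\cong\R^{N+1}$.  Hence
\begin{equation}\label{eta}
  \ph_\omega=F^*\omega+d\eta_\omega
\end{equation}
for a form $\eta_\omega$ compactly supported in $\Omega\times(0,3)$.

\emph{The scale.}  Let $\rho_2$ be the scale function given by
Lemma \ref{scale}(b) for the maximum of $1/\rho_1$ and the functions
$|\alpha_\omega|_\gamma^{1/r}$.  Then $\rho_2\le\rho_1$.  By \eqref{codim},
\eqref{moderate} and Lemma \ref{primitive},
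\begin{equation}\label{total}
  \int_{\Omega_{C'}}\rho_2^{-(N+1)}\lesssim\VV\qquad\text{for every bounded }C'.
\end{equation}
Put $\rho(y,t)=\chi(t+1)\rho_1(y)+(1-\chi(t+1))\rho_2(y)$, where we take
$0\le\chi\le1$.  This is a scale function on $Z\times\R$, equal to $\rho_1$ for
$t\le0$ and to $\rho_2$ for $t\ge1$.  So
$$X=\bigl(Z\times\R,\ \rho^{-2}(\gamma+dt^2)\bigr)$$
is tame.  Since $\rho\le\rho_1$, the map $(y,t)\mapsto f(y)$ has bounded
Lipschitz constant on $X$, and the form $\chi f^*\omega$ is bounded.  The form
$\chi'\,dt\wedge\alpha_\omega$ has degree at least $r$ and is supported where
$\rho=\rho_2$, so its norm on $X$ is
$\lesssim\rho_2^r|\alpha_\omega|_\gamma\le1$.  Thus every $\ph_\omega$ is bounded
on $X$.

\emph{The nullhomotopy.}  Triangulate $X$, and let $A$ be the union of the
simplices that miss $\bar\Omega\times[0,3]$.  Near each point of $A$, the map $F$
is either $f$ or constant, so its Lipschitz constant is bounded there.
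Integrating the forms $\eta_\omega$ over simplices gives cochains $b_j$ that
vanish on $A$, and \eqref{eta} shows that $c_j(F)+\delta b_j$ is bounded.
Proposition \ref{shadow} now gives a map $F':X\to T$ with bounded Lipschitz
constant which agrees with $F$ on $A$.  The simplices have bounded diameter and
$\rho\le1$, so $F'=F$ outside $\Omega_{C'}\times[-C',C']$ for a bounded $C'$.

\emph{The preimage.}  Let $O$ be the preimage under $F'$ of the open unit disk
bundle.  On $O$, replace $F'$ by an average of its values at the points of a fine
net, formed in a Euclidean space containing $\xi$ and projected back to $\xi$.
Interpolate between this average and $F'$ itself in the region
$-C'-2\le t\le-C'-1$, where $F'=f$ is already tame.  The result is a tame map
$O\to\xi$, uniformly close to $F'$, which equals $f$ for $t\le-C'-2$.  Apply
Lemma \ref{trans} to its fiber coordinate, keeping it fixed for $t\le-C'-3$.

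The zero set is a tame $(n+1)$-dimensional submanifold of $X$.  Its normal bundle
is pulled back from $\xi$, so it is oriented in the oriented case.  For
$t\le-C'-3$ it is the product of $e(M)$ with a ray.  Let $W_0$ be its part with
$t\ge-C'-3$.  Then $W_0$ lies in $\Omega_{C'}\times[-C'-3,C']$, so
Lemma \ref{trans} and \eqref{total} give $\vol W_0\lesssim\VV$.

\emph{The collar.}  The rest of the zero set is $M\times[0,\infty)$, with metric
$(\rho_1\circ e)^{-2}(e^*\gamma+ds^2)$.  We modify this metric to recover $g$.
For $1\le s\le2$, interpolate smoothly from $\rho_1\circ e$ to $1$.  For
$2\le s\le3$, interpolate from $e^*\gamma$ to the uniformly equivalent metric
$k^2g$.  The result is tame by Lemma \ref{scale}(a).  The part with $s\le3$ has
volume
$$\lesssim\int_{M_k}(\rho_1\circ e)^{-(n+1)}\lesssim\VV$$
by \eqref{moderate}, since $e$ is at bounded distance from $\Phi$.

Replace the part with $s\ge3$ by a \emph{funnel} of length $\log_2k+O(1)$, with
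metric $\ell(s)^2g+ds^2$.  Here $\ell$ decreases from $k$ to $1$, is comparable
to $k2^{-s}$, and is constant near the start and on the last three units of
length; and $\log\ell$ has bounded derivatives.  The funnel is tame because
$\ell\ge1$, and its volume is $\lesssim Vk^n$.  We have obtained a tame
(oriented) manifold $W$ with boundary $(M,g)$ and volume $\lesssim\VV$.  \qed

\section{Cancelling repeated pieces}\label{S:pair}

There are few manifolds of bounded geometry and very small volume.  So if a
null-cobordism is cut into very small pieces, most of them can be matched with
others of the same shape, and a matched pair can be replaced by a cylinder.  A
similar count underlies the familiar logarithmic savings in circuit complexity.
The cylinder need not respect orientations, which is why Theorem \ref{unor} is
restricted to the unoriented case.

We need the proof of Cheeger's finiteness theorem \cite{Chee,Pet}, with the
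number of cases counted.

\begin{lem}\label{count}
  For $v\ge1$, the closed tame $n$-manifolds of volume $\lesssim v$ fall into
  $\exp(O(v^2))$ classes, such that any two in the same class are related by a
  tame diffeomorphism with tame inverse.
\end{lem}
\begin{proof}
  Number the $\lesssim v$ points $p_i$ of a $\delta$-net, and take normal
  coordinates $\phi_i$ about them.  For each pair, record whether
  $d(p_i,p_j)<10\delta$.  If so, record the transition map on the ball of radius
  $10\delta$, to within a small constant $\epsi$ in $C^2$.  By precompactness
  there are boundedly many possibilities for each pair, and hence
  $\exp(O(v^2))$ records.

  If two manifolds have the same record, then the local maps
  $\phi_i'\phi_i^{-1}$ between them agree to within $O(\epsi)$ in $C^1$ on
  overlaps.  Their Riemannian center of mass, weighted by a tame partition of
  unity, is a tame map which is $C^1$-close to each of them.  The same
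  construction gives a map in the other direction.  Both composites are
  $C^1$-close to the identity, so for small $\epsi$ they are diffeomorphisms.
  Thus the first map is a diffeomorphism.  Its inverse has bounded derivative and
  is therefore tame.
\end{proof}

\begin{prop}\label{pair}
  Let $W$ be a compact tame $(n+1)$-manifold, and let $A\subset W$ be a closed
  set containing the $2$-neighborhood of $\partial W$.  Suppose that every
  component of $W\setminus A$ has volume at most $v$, where $v\ge1$.  Then
  $\partial W$ bounds a tame manifold, possibly nonorientable, of volume
  $\lesssim\vol N_1(A)+\exp(O(v^2))$.
\end{prop}
\begin{proof}
  Take a tame function equal to $-1$ on $A$ and to $1$ outside the
  $\frac12$-neighborhood of $A$, and make it uniformly transverse by
  Lemma \ref{trans}.  Its zero set $Y$ divides $W$ into $W_-$ and $W_+$, with
  $A\subset W_-\subset N_1(A)$.  Since $Y$ has a tame tubular neighborhood of
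  radius $\gtrsim1$, we have $\vol Y\lesssim\vol N_1(A)$, and every component $U$
  of $W_+$ has $\vol\partial U\lesssim\vol U\le v$.  Modify the metric in this
  neighborhood to be a product near $Y$.

  Sort the components $U$ by the class of $\partial U$ in Lemma \ref{count}, and
  match them in pairs within each class.  For each pair $U,U'$, delete both and
  join $\partial U$ to $\partial U'$ by a cylinder of unit length, attached by a
  tame diffeomorphism.  Interpolating between the two metrics along the cylinder
  keeps the manifold tame.  The cylinders have total volume $\lesssim\vol Y$.  At
  most one component in each class is unmatched, and these have total volume
  $\lesssim v\exp(O(v^2))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unor}]
  By Lemma \ref{ricci} and Theorem \ref{main}, we may assume that $M$ is tame and
  $V$ is large.  Put
  $$L=\frac{\log_2k}{8(n+1)}.$$
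  We must find a tame null-cobordism of volume $\lesssim\VV/L$.  Let $W$ be the
  manifold built in Section \ref{S:cob}.  There are no characteristic forms, so
  $1/\rho_2$ is moderate.

  Define $\pi:W\to\Omega_{C'}$ by projection on $W_0$, and by $(q,s)\mapsto e(q)$
  on the collar, including the funnel.  Put $\dil=k/\ell(s)$ on the funnel and
  $\dil=1$ elsewhere.  Then $\pi$ has Lipschitz constant $\lesssim\dil(x)$ on the
  unit ball about $x$.  Because $n\ge2$,
  \begin{equation}\label{dil}
    \int_W\dil\lesssim\VV+\int_0^\infty Vk^n2^{-(n-1)s}\,ds\lesssim\VV.
  \end{equation}
  We apply Proposition \ref{pair} to the closure $A$ of the union of three sets.

  The first is $A_1=\{\dil\ge L\}$, the narrow end of the funnel.  It contains
  the $2$-neighborhood of $\partial W$, and $\vol N_1(A_1)\lesssim Vk^nL^{-n}$.

  The second comes from a random partition of $Z$.  Cut each factor $\HH$ along
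  the lines $a\in L(\alpha+\mathbb Z)$.  Then cut each strip $a_*\le a\le a_*+L$
  along the lines $x\in2^{-a_*}L(\alpha'+\mathbb Z)$.  Here $\alpha$ and
  $\alpha'$ are independent and uniform in $[0,1]$.  Let $\Sigma\subset Z$ be the
  union of the resulting walls.  A ball of radius $R$ in $\HH$ meets a cut of the
  first kind with probability at most $2R/L$.  If it stays in one strip, then $x$
  varies on it by at most $2R2^{-a_*}$, so the same bound holds for cuts of the
  second kind.  Thus a ball of radius $R$ in $Z$ meets $\Sigma$ with probability
  $\lesssim R/L$.  By \eqref{dil}, we can choose $\Sigma$ so that
  $A_2=\pi^{-1}(\Sigma)$ has $\vol N_1(A_2)\lesssim\VV/L$.

  The third consists of the crowded places.  Cover $\Omega_{C'}$ by the unit
  balls about the points $y_j$ of a net, and let
  $Y_j=\pi^{-1}(B(y_j,1))\setminus A_1$.  We claim that
  $$\vol N_1(Y_j)\lesssim L\mu(y_j)$$
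  for a moderate function $\mu$.  Outside the funnel, this holds without the
  factor $L$, because $1/\rho_1$ and $1/\rho_2$ are moderate.  In the funnel,
  $e^{-1}(B(y_j,1))$ is covered by a moderate number of unit balls of $M_k$.
  Each contributes bounded volume per unit of length, over a length $\lesssim L$.
  This proves the claim.  By \eqref{moderate}, $\sum_j\mu(y_j)^2\lesssim\VV$.  So
  if $A_3$ is the union of the $Y_j$ with $\mu(y_j)>L^2$, then
  $$\vol N_1(A_3)\lesssim L\sum_j\mu(y_j)^2/L^2\lesssim\VV/L.$$

  A component of $W\setminus A$ lies over a single component of
  $Z\setminus\Sigma$.  The latter meets $\lesssim(L^22^L)^{n+1}$ of the balls
  $B(y_j,1)$.  So the component of $W\setminus A$ is covered by this many sets
  $Y_j$, each with $\mu(y_j)\le L^2$, and its volume is
  $$\lesssim L^3(L^22^L)^{n+1}\lesssim k^{1/4}.$$
  Proposition \ref{pair} now gives a tame null-cobordism of $(M,g)$ with volume
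  $$\lesssim\VV/L+\exp(O(k^{1/2}))\lesssim\VV/L.$$
  Since $L$ is comparable to $\log\log V$, the theorem follows.
\end{proof}

\end{document}
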